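\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\spn}{\mathfrak{sp}_{2n}}
\newcommand{\ul}{{\underline{\lambda}}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}

\begin{document}

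\title{On link homology and the slice genus outside type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Webster's link homology for a simple Lie algebra and minuscule labels, a setting that includes the vector representation of $\spn$. We deform this homology over a polynomial ring with one variable for each root length, and prove an analogue of Lee's theorem for the deformation. We then prove Webster's conjecture that his homology is functorial under link cobordisms. Finally, every minuscule representation yields concordance homomorphisms that bound the slice genus and are sharp on positive braid closures. In types $B$ and $C$, the two root lengths give a piecewise linear one-parameter family of such homomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

A link homology theory gives information about surfaces in four-space once it has two further pieces of structure: maps induced by link cobordisms, and a deformation simple enough that these maps can be computed. For Khovanov homology, the first was provided in \cite{Ja,Kh,BN} and the second by Lee \cite{Lee}. Rasmussen \cite{Ra} combined them to bound the slice genus and to reprove the Milnor conjecture. There is now a parallel theory for $\mathfrak{sl}_N$, with deformations \cite{Go,RW}, slice genus bounds \cite{Wu,Lo,LL}, and functoriality \cite{ETW}. All of this work starts from complexes of webs.

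For other Lie algebras, link homologies were constructed by Webster \cite{We}, using derived categories of modules over his tensor product algebras. When the labels are minuscule, he assigns a map to each movie presentation of a cobordism, and conjectures that this makes the theory functorial \cite[Chapter 8]{We}. Rose and Tatham \cite{RT} proposed a program for obtaining topological applications outside type $A$ by retracing the type $A$ path, from webs to foams to deformations. Its first step has been completed in types $C$ and $B$ \cite{BERT,BER2}. Related constructions include spin link homology \cite{BER1}, which comes from an involution on a type $A$ theory, and the Floer-theoretic approach of Aganagic \cite{Ag}. To our knowledge, Webster's conjecture has remained open outside type $A$, and no Lee deformation or slice genus bound was known for his theory there.

In this paper we obtain all three, uniformly for minuscule labels, without passing through webs or foams. The tensor product algebras have central elements given by sums of dots. We use these as potentials, that is, we consider complexes equipped with a null-homotopy for their action. This construction is familiar from the study of complete intersections \cite{AB}. Our reason for trying it is the result of \cite{BLPPW} that degree two central elements of a Koszul algebra correspond to deformations of its dual.

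The main step is to show that the deformed categories become semisimple when the deformation parameters are inverted. We first prove that every module with black strands but no red strand vanishes in this limit. It follows that the standard modules can be replaced by their left-right mirror images. The standard modules are semiorthogonal in one order and their mirror images in the opposite order, so they must be orthogonal.

In Section \ref{sec:back}, we recall Webster's construction and state our results. Section \ref{sec:def} defines the deformation, and Section \ref{sec:ss} proves semisimplicity. In Section \ref{sec:cob} we compute the localized invariant and prove functoriality. Section \ref{sec:conc} contains the applications to concordance.

\section{Background and statement of results}\label{sec:back}

\subsection{Tensor product algebras}

We work over $\C$. Let $\g$ be a simple Lie algebra of type $A$, $B$, $C$, $D$, $E_6$, or $E_7$, with simple roots $\alpha_1,\dots,\alpha_r$. We normalize the invariant form so that short roots have $(\alpha,\alpha)=2$, regarding all roots as short in the simply-laced case. Set $d_i=(\alpha_i,\alpha_i)/2\in\{1,2\}$ and $c_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$. A non-zero dominant weight $\lambda$ is \emph{minuscule} if $|\langle\alpha^\vee,\lambda\rangle|\leq 1$ for all roots $\alpha$. The weights of the irreducible representation $V_\lambda$ then form one Weyl group orbit. We write $\lambda^*$ for the highest weight of $V_\lambda^*$.

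All modules are graded. The \emph{degree} of an element or a map is a pair (homological degree, internal degree), and $\Ext$ denotes the direct sum over all degrees. We often omit shifts that play no role.

Let $\ul=(\lambda_1,\dots,\lambda_m)$ be a sequence of minuscule weights. Webster's algebra $\tT^\ul$ \cite[Chapter 4]{We} is spanned by diagrams with $m$ red strands, which are labeled by $\ul$ and do not cross each other, and black strands, which are labeled by simple roots and carry dots. A dot on an $i$-labeled strand has internal degree $2d_i$. For $m=0$ this is the KLR algebra $\bigoplus_\beta R(\beta)$ of \cite{KL,Ro}. For $i\neq j$ we take the defining polynomials
\[
Q_{ij}(u,v)=\pm(u^{-c_{ij}}-v^{-c_{ji}}) \ \text{ if } c_{ij}\neq0,
\qquad Q_{ij}(u,v)=1 \ \text{ if } c_{ij}=0.
\]
Horizontal slices of diagrams are \emph{words} in red and black letters, and each word gives an idempotent. The words \emph{of a module} are those whose idempotents act non-trivially. The algebra $T^\ul$ is the quotient of $\tT^\ul$ by all words that begin with a black letter.

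The \emph{weight} of a word is the sum of its red labels minus the sum of its black labels. Both algebras are direct sums over weights, e.g.\ $T^\ul=\bigoplus_\mu T^\ul_\mu$, and we work with one weight at a time. Top-bottom reflection of diagrams gives a duality on finite-dimensional modules. Left-right reflection, with a sign for each crossing of equally labeled black strands, identifies $\tT^\ul$ with the algebra for the reversed sequence.

We use the following facts from \cite[Chapters 3--5]{We}; see also \cite{KK} for (T2).

\begin{enumerate}[label=(T\arabic*)]
\item Induction along horizontal juxtaposition of diagrams is an exact bifunctor $M\circ N$ on $\tT$-modules, left adjoint to the exact restriction functor $\Res$. The space $M\circ N$ is a direct sum of copies of the word spaces of $M\boxtimes N$, one for each shuffle that keeps the red letters in order, and its restrictions have the usual Mackey filtrations. (As for KLR algebras, this comes from the basis theorem.)

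\item For one red strand, $T^\lambda_\mu$ is a matrix algebra if $\mu$ is a weight of $V_\lambda$, and is zero otherwise. We denote its simple module by $L_\mu$.

\item Each $T^\ul_\mu$ is finite-dimensional and quasi-hereditary. The standard modules are
\[
\Delta_a=L_{a_1}\circ\dots\circ L_{a_m},
\]
where $a=(a_1,\dots,a_m)$ and $a_j$ is a weight of $V_{\lambda_j}$. The costandard modules $\nabla_a$ are their duals. The Grothendieck group is identified with the $U_q(\g)$-module $V_{\lambda_1}\otimes\dots\otimes V_{\lambda_m}$, and $[\Delta_a]$ is a pure tensor of weight vectors.

\item There is a categorical $\g$-action on $T^\ul$-modules by exact functors $E_i,F_i$. Let $\C$ be the simple module of weight $\sum\lambda_j$. The direct sum of the projective modules $F_{i_1}\cdots F_{i_k}\C$ is faithful.
\end{enumerate}

\subsection{Webster's tangle invariant}

Tangles are oriented, and their components are labeled by minuscule weights. Diagrams are composites of crossings, cups, and caps. A horizontal slice gives a sequence $\ul$, to which a $\lambda$-labeled strand contributes $\lambda$ if it points up and $\lambda^*$ if it points down. Set
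\[
\delta(\lambda)=\big(\langle 2\rho^\vee,\lambda\rangle,\,-(2\rho,\lambda)\big).
\]
To each diagram, Webster assigns a weight-preserving functor between the categories $D^b(T^\ul)$. These functors have the following properties \cite[Chapters 6--8]{We}.

\begin{enumerate}[label=(W\arabic*)]
\item Up to shift, crossings act by an equivalence $B_j=\mathfrak{B}_j\otimes^L-$ or its inverse. The bimodule $\mathfrak B_j$ is spanned by diagrams in which the red strands $j$ and $j+1$ cross once. The functor $B_j$ induces the braiding on Grothendieck groups. If $a_{j+1}=\lambda_{j+1}$, then $B_j\Delta_a\cong\Delta_{s_ja}$ up to an internal shift, where $s_j$ swaps the entries $j$ and $j+1$.

\item Up to shift, a cup to the right of all other strands acts by $C=-\circ\cL$, where $\cL$ is a simple $T_0^{(\lambda,\lambda^*)}$-module. The functor $K$ of the cap that closes this cup to a circle is biadjoint to $C$ up to shift. The adjunction maps $\id\to KC$ and $KC\to\id$ have degree $-\delta(\lambda)$. The maps $CK\to\id$ and $\id\to CK$ have degree $\delta(\lambda)$.

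\item Isotopic framed tangles give isomorphic functors, which induce the Reshetikhin--Turaev maps. A change of framing shifts the degree.
\end{enumerate}

We remove the framing dependence in the usual way, by shifting each crossing of two equally labeled strands according to its sign. The functor of a link $L$ is then a complex of vector spaces, whose homology we denote by $H_\g(L)$.

\subsection{Statement of results}

Let $\bS=\C[U_1]$ if $\g$ is simply-laced, and $\bS=\C[U_1,U_2]$ otherwise, with
\[
\deg U_d=(2,-2d).
\]
Let $\bF$ be obtained from $\bS$ by inverting the variables. Every graded $\bF$-module is free. A \emph{state} of a labeled tangle or surface assigns to each $\lambda$-labeled component a weight of $V_\lambda$.

\begin{thm}\label{thmLee}
To each labeled link $L$ one can assign a bigraded complex $\cC(L)$, free of finite rank over $\bS$ and well-defined up to homotopy equivalence, such that:
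\begin{enumerate}
\item setting the variables $U_d$ to zero gives a complex with homology $H_\g(L)$;
\item the homology of $\cC(L)\otimes_\bS\bF$ is a direct sum of rank one $\bF$-modules, one for each state of $L$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thmFunct}
The complexes $\cC(L)$ extend to a functor from the category of labeled oriented links and isotopy classes of smooth cobordisms in $\R^3\times[0,1]$ to the homotopy category of complexes over $\bS$. A cobordism with components $\Sigma_j$ labeled by $\lambda_j$ induces a map of degree $-\sum_j\chi(\Sigma_j)\,\delta(\lambda_j)$. In particular, $H_\g$ is functorial, with no scalar ambiguity.
\end{thm}

The maps are the ones Webster proposes, composed of adjunction maps and the isomorphisms for isotopies, with each factor suitably rescaled. Thus Theorem \ref{thmFunct} proves his conjecture.

Now fix a minuscule weight $\lambda$. Call a linear function $\ell\colon\R^2\to\R$ \emph{admissible} if $\ell(\delta(\lambda))=1$ and $\ell(\deg U_d)\geq0$ for each variable of $\bS$.

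\begin{thm}\label{thmSlice}
For each admissible $\ell$, the deformation determines a homomorphism $s_\ell$ from the smooth concordance group to $\R$. If a knot $J$ is the closure of a braid with $b$ strands and writhe $w$, then
\[
w-b+1\;\leq\; s_\ell(J)\;\leq\;2g_4(J).
\]
For closures of positive braids, both inequalities are equalities. The function $\ell\mapsto s_\ell(J)$ is continuous and piecewise linear.
\end{thm}

\begin{example}
Let $\g=\spn$ with $n\geq2$, and let $V_\lambda$ be the vector representation. Then $H_\g$ categorifies the uncolored link polynomial of \cite{RT,BERT}, normalized by the writhe, and $\delta(\lambda)=(2n-1,-2n)$. The admissible functions form the interval
\[
\ell_t(\deg U_1)=\frac{1-t}{n-1},\qquad \ell_t(\deg U_2)=2t,\qquad 0\leq t\leq1.
\]
Hence $\spn$ link homology assigns to each knot a piecewise linear function on $[0,1]$, formally similar to the $\Upsilon$ invariant of \cite{OSS}.
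\end{example}

\begin{rem}
We do not treat non-minuscule labels, so we say nothing about types $G_2$, $F_4$, and $E_8$. We also do not determine whether the homomorphisms $s_\ell$ are independent of those known in type $A$.
\end{rem}

\section{The deformed tangle invariant}\label{sec:def}

\subsection{Mixed complexes}

The index $d$ always ranges over the variables of $\bS$. Let $A$ be a graded algebra with central elements $p_d$ of internal degree $2d$. Let $A[\e]$ be the dg algebra obtained by adjoining exterior variables $\e_d$ of degree $(-1,2d)$, with $\partial\e_d=p_d$.

\begin{defn}
A \emph{mixed complex} over $A$ is a dg $A[\e]$-module with finite-dimensional cohomology. We write $D_\e(A)$ for their derived category, and $\Hom^\bullet$ for its morphisms of all degrees.
\end{defn}

A finite-dimensional module killed by the $p_d$, such as a simple module, is a mixed complex with $\e_d=0$. We reserve $\Ext$ for morphisms between the underlying complexes of $A$-modules.

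Let $\Lambda=\C[\e]$ be the case $A=\C$. For a bounded below dg $\Lambda$-module $M$, the complex $\RHom_\Lambda(\C,M)$ is represented by
\[
\mathbf{K}(M)=\Big(M\otimes\bS,\ \partial+\sum_d U_d\,\e_d\Big).
\]
In particular, $\Hom^\bullet(\C,\C)=\bS$. The category $D_\e(\C)$ acts on $D_\e(A)$ by tensor product over $\C$, with $\e_d$ acting by the Leibniz rule. This makes $D_\e(A)$ an $\bS$-linear category. Let $D^\infty(A)$ have the same objects, with morphisms
\[
\Hom^\infty(X,Y)=\Hom^\bullet(X,Y)\otimes_\bS\bF.
\]
We call $X$ \emph{negligible} if it is zero in $D^\infty(A)$. Since localization is exact, negligible objects form a thick subcategory of $D_\e(A)$.

\begin{lem}\label{lem:mixed}
Let $X$ and $Y$ be mixed complexes.
\begin{enumerate}[label=(\alph*)]
\item If the cohomology of $X$ lies in one homological degree, then $X$ is isomorphic to its cohomology with $\e_d=0$. Morphisms of homological degree zero between modules are module maps.
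\item $\RHom_A(X,Y)$ is naturally a dg $\Lambda$-module, and $\Hom^\bullet(X,Y)$ is the cohomology of $\mathbf K(\RHom_A(X,Y))$. Thus $\Hom^\bullet(X,Y)$ vanishes if $\Ext(X,Y)=0$, and is free of rank one if $\dim\Ext(X,Y)=1$. If $\Ext(X,Y)$ is finite-dimensional, its Euler characteristic equals that of $\Hom^\infty(X,Y)$ over $\bF$.
\item Let $N$ be a finite-dimensional $A$-module on which the kernel and image of $p_d$ coincide, and on which the other central element, if present, acts by zero. Then $N/p_dN$ is negligible.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows by truncation, since $A[\e]$ lies in non-positive homological degrees.

For (b), replace $X$ by a semifree resolution $P$ over $A[\e]$. It is also semifree over $A$. The $\e_d$ act on $\Hom_A(P,Y)$ by supercommutator, and
\[
\Hom_{A[\e]}(P\otimes M,Y)=\Hom_\Lambda(M,\Hom_A(P,Y)).
\]
Taking $M$ to be the standard resolution of $\C$ gives the first claim. The others follow, using (a) and the fact that the $U_d$ have even homological degree.

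For (c), put $M=N/p_dN$. The operator $U_d$ on $M$ is the connecting map of
\[
0\to\e_dM\to M\oplus\e_dM\to M\to0,
\]
so it suffices to split the last map in $D_\e(A)$. Consider the complex $p_dN\hookrightarrow N$ in homological degrees $-1$ and $0$, with $\e_d$ acting by $p_d\colon N\to p_dN$. This is a mixed complex quasi-isomorphic to $M$. The assignments $n\mapsto[n]$ in degree $0$ and $p_dn\mapsto\e_d[n]$ in degree $-1$ give the splitting.
\end{proof}

Suppose that $A'$ is a second such algebra. A \emph{mixed bimodule} is a mixed complex over $A\otimes (A')^{\mathrm{op}}$ for the elements $p_d\otimes1-1\otimes p_d$. Derived tensor products of mixed bimodules are mixed by the Leibniz rule, and derived $\Hom$ complexes are mixed by the supercommutator.

When the algebras are finite-dimensional and of finite global dimension, a mixed bimodule $M$ therefore gives an $\bS$-linear functor $D_\e(A')\to D_\e(A)$. Its adjoints are given by the mixed bimodules $\RHom_A(M,A)$ and $\RHom_{A'}(M,A')$. Indeed, the usual evaluation and action maps commute with the $\e_d$, and whether a map is a quasi-isomorphism can be checked after forgetting the $\e_d$. For the same reason, $M$ is invertible if its underlying complex of bimodules is.

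\subsection{Lifting Webster's functors}

The sum of the dots on all $i$-labeled strands is central in $\tT^\ul$. We take
\begin{equation}\label{eq:potential}
p_d=\sum_{i\,:\,d_i=d}3^i\cdot(\text{sum of the dots on all $i$-labeled strands}).
\end{equation}
The powers of $3$ serve only as sufficiently generic positive constants. On $M\circ N$, the element $p_d$ acts as the sum of its actions on the factors. Hence $\circ$ extends to mixed complexes and is $\bS$-linear in each variable. In particular, a product with a negligible factor is negligible. Also, each $\Delta_a$ is killed by the $p_d$.

The left and right actions of $p_d$ agree on $\mathfrak B_j$, since sums of dots slide through all diagrams. They also agree on the bimodule that represents $C$, since $\cL$ is simple. We regard these as mixed bimodules with $\e_d=0$. To inverse crossings and rightmost caps we assign their right adjoints, and we use Webster's shifts throughout. Any other cup is isotopic to a rightmost cup followed by a braid. We fix such a braid, and use its inverse for the corresponding cap. This assigns to each diagram $D$ a mixed bimodule $\Phi(D)$ whose underlying functor is Webster's.

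\begin{prop}\label{prop:lift}
Up to isomorphism, $\Phi(D)$ depends only on the isotopy class of the tangle. The adjunctions in (W2) lift to mixed bimodules, for cups and caps in any position.
\end{prop}

\begin{proof}
The functor $C$ is exact, so its left adjoint preserves projective modules. Consequently, a sequence of rightmost caps followed by a sequence of rightmost cups sends the regular module to a complex with cohomology in one homological degree.

Let $D$ and $D'$ be two diagrams of such a tangle. Evaluate the isomorphism of (W3) on the regular module. By naturality, $\Phi(D)$ and $\Phi(D')$ have isomorphic cohomology bimodules, lying in one homological degree. Lemma \ref{lem:mixed}(a) gives $\Phi(D)\cong\Phi(D')$. Since braids act invertibly, the same holds for any tangle obtained from one of these by composing with braids at the top and bottom.

Diagrams of isotopic tangles are related by Reidemeister moves, zigzag moves, slides of a strand past a cup or cap, and exchanges of the heights of distant generators. The tangle in each of these moves has the form just treated, which proves the first claim.

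By (W2), the right adjoint of the mixed bimodule for $K$ has underlying functor a shift of the exact functor $C$. Lemma \ref{lem:mixed}(a) identifies it with the same shift of the mixed bimodule for $C$. Composing with braids gives the other positions.
\end{proof}

For a link $L$, the object $\Phi(L)$ is a dg $\Lambda$-module. By resolving and truncating, we may take it to be finite-dimensional. We define
\[
\cC(L)=\mathbf K(\Phi(L)).
\]
The functor $\mathbf K$ sends quasi-isomorphisms of finite-dimensional modules to homotopy equivalences. Thus $\cC(L)$ is a link invariant satisfying part (1) of Theorem \ref{thmLee}.

\section{Root modules and semisimplicity}\label{sec:ss}

In this section we determine the category $D^\infty(T^\ul)$. We do so by way of the larger algebra $\tT^\ul$, which has a left-right symmetry that $T^\ul$ lacks.

\subsection{Modules without red strands}

Fix a convex order on the positive roots. We recall the following from \cite{Mc} and \cite[Sections 2--3]{BKM}. For each positive root $\gamma$ there is a simple \emph{cuspidal} $R(\gamma)$-module $S(\gamma)$, with these properties.
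\begin{itemize}
\item The sum of the labels in any proper, non-empty initial segment of a word of $S(\gamma)$ is a sum of positive roots smaller than $\gamma$. By convexity, $\gamma$ itself is not such a sum.
\item The simple $R(\beta)$-modules can be ordered so that each is the head of a product of cuspidal modules, all of whose other composition factors are strictly smaller.
\item There is a finitely generated \emph{root module} $N(\gamma)$ with endomorphism algebra $\C[x]$, where $x$ has internal degree $(\gamma,\gamma)$. It is free over $\C[x]$, and $N(\gamma)/xN(\gamma)\cong S(\gamma)$.
\end{itemize}

\begin{lem}\label{lem:root}
Let $d=(\gamma,\gamma)/2$. Then $p_d$ acts on $N(\gamma)$ as a non-zero multiple of $x$.
\end{lem}

\begin{proof}
By degree, $p_d$ acts as a multiple of $x$. It suffices to show that it is non-zero on the ungraded module $M=N(\gamma)/(x-1)N(\gamma)$, which has the same words as $S(\gamma)$.

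Decompose the word spaces of $M$ into generalized eigenspaces for the dots. Each eigenspace gives a sequence of pairs $(i,u)$, consisting of a label and an eigenvalue. The center of $R(\gamma)$ consists of the symmetric polynomials in the dots, and it acts on $M$ by scalars. Hence the multiset of pairs is the same for all eigenspaces. Not all eigenvalues are zero. Otherwise the positive degree part of the center would kill $N(\gamma)$, which is infinite-dimensional and finitely generated over the center.

Call $(i,u)$ and $(j,v)$ \emph{linked} if they are equal, or if $i\neq j$ and $Q_{ij}(u,v)=0$. If two adjacent pairs in a sequence are not linked, then the intertwiner on those two strands is invertible on the eigenspace, so the sequence with these pairs swapped also occurs. Suppose that the multiset splits into two non-empty parts with no links between them. Then either part can be moved to the front. The labels in each part thus add up to a sum of roots smaller than $\gamma$, and so $\gamma$ is such a sum. This is impossible, so the multiset is connected under linking.

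If $\g$ is simply-laced, it follows that all eigenvalues equal some $z\neq0$. Then $p_1$ acts by a positive multiple of $z$.

In types $B$ and $C$, it follows that there is $z\neq0$ such that the eigenvalues are $\pm z$ on short strands and $z^2$ on long strands. Write $\gamma=\sum\gamma_i\alpha_i$, so $0\leq\gamma_i\leq2$. If $\gamma$ is long, it involves a long simple root, and $p_2$ acts by a positive multiple of $z^2$. If $\gamma$ is short, then $\gamma_i$ is odd for some short $\alpha_i$, since otherwise $4$ would divide $(\gamma,\gamma)$. Now $p_1$ acts by
\[
z\sum_{i\,:\,d_i=1}3^im_i,\qquad |m_i|\leq 2,\qquad m_i\equiv\gamma_i \pmod 2.
\]
Some $m_i$ is non-zero, and the first such is not divisible by $3$. Hence the sum is non-zero.
\end{proof}

\begin{prop}\label{prop:black}
For $\beta\neq0$, every simple $R(\beta)$-module is negligible.
\end{prop}

\begin{proof}
Consider $N(\gamma)/x^2N(\gamma)$, and let $d=(\gamma,\gamma)/2$. By Lemma \ref{lem:root}, the kernel and image of $p_d$ coincide. The other central element acts by zero for degree reasons. Lemma \ref{lem:mixed}(c) shows that $S(\gamma)$ is negligible. Hence so is every non-empty product of cuspidal modules. The result follows by induction along the order on simple modules.
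\end{proof}

\subsection{Comparison of $T^\ul$ and $\tT^\ul$}

\begin{lem}\label{lem:exc}
For each weight $\mu$ of $V_\lambda$, we have $\Ext_{\tT^\lambda}(L_\mu,L_\mu)=\C$.
\end{lem}

\begin{proof}
We induct on the number of black strands, the case $\mu=\lambda$ being trivial. Otherwise $\mu=\nu-\alpha_i$ for a weight $\nu$ of $V_\lambda$, and up to shift $F_iL_\nu=L_\mu$ and $E_iL_\mu=L_\nu$. We claim that there is an exact sequence of $\tT^\lambda$-modules
\begin{equation}\label{eq:KK}
0\to R(\alpha_i)\circ L_\nu\to L_\nu\circ R(\alpha_i)\to L_\mu\to0.
\end{equation}

All words of $L_\nu$ begin with the red letter. A word of $L_\nu\circ R(\alpha_i)$ therefore begins with a black letter only for the shuffle that carries the new strand to the far left. By the Mackey filtration, the sum of these word spaces is $R(\alpha_i)\boxtimes L_\nu$. Adjunction gives the first map in \eqref{eq:KK}, and it is bijective on words that begin with a black letter.

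On words that begin with the red letter, the two products are the corresponding products of KLR modules. The map carries the new strand across all other black strands and multiplies by the cyclotomic power of its dot. By \cite[Theorem 4.7]{KK}, this map is injective with cokernel $F_iL_\nu$. This proves the claim.

Now apply $\Ext(-,L_\mu)$ to \eqref{eq:KK} and use adjunction. The left term gives zero, because no word of $L_\mu$ begins with a black letter. The middle term gives $\Ext(L_\nu,E_iL_\mu)$, which is one-dimensional by induction.
\end{proof}

For sequences $a,b$ with the same sum, write $a\succeq b$ if $a_1+\dots+a_j\geq b_1+\dots+b_j$ in the dominance order for all $j$.

\begin{lem}\label{lem:ff}
The following hold.
\begin{enumerate}[label=(\alph*)]
\item $\Ext_{\tT}(\Delta_a,\Delta_b)=0$ unless $a\succeq b$.
\item The functors $D^b(T^\ul)\to D^b(\tT^\ul)$ and $D_\e(T^\ul)\to D_\e(\tT^\ul)$ are fully faithful.
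\item Let $X,Y$ be modules over one algebra $T^\ul_\mu$, and $M,N$ modules over another. Then, naturally,
\[
\Ext_T(X\circ M,Y\circ N)\cong\Ext_T(X,Y)\otimes\Ext_T(M,N).
\]
In particular, $-\circ\cL$ is fully faithful on module categories.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Res_a$ be the restriction functor that cuts a word into $m$ segments, the $j$th having weight $a_j$ and containing the $j$th red letter. In a word of $\Delta_b$, the black letters from each factor lie to the right of that factor's red letter. The first $j$ segments can thus contain only letters from the first $j$ factors. It follows that $\Res_a\Delta_b=0$ unless $a\succeq b$, and that $\Res_a\Delta_a=L_{a_1}\boxtimes\dots\boxtimes L_{a_m}$. Adjunction gives (a).

The same statements about restrictions hold for $\nabla_b$. Duality gives
\[
\Ext_{\tT}(\Delta_a,\nabla_b)\cong\Ext_{\tT}(\Delta_b,\nabla_a),
\]
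so this space vanishes unless $a=b$. For $a=b$ it is $\C$, by Lemma \ref{lem:exc}. These are also the values over the quasi-hereditary algebra $T^\ul$. The standard modules generate $D^b(T^\ul)$, and so do the costandard modules. This proves the first half of (b), and Lemma \ref{lem:mixed}(b) gives the second.

For (c), all words of $N$ begin with a red letter, so the relevant restriction of $Y\circ N$ is $Y\boxtimes N$. The formula over $\tT$ follows by adjunction, and (b) transfers it to $T$.
\end{proof}

\subsection{The localized category}

\begin{thm}\label{thm:ss}
In $D^\infty(T^\ul)$, we have $\Hom^\infty(\Delta_a,\Delta_a)=\bF$ and $\Hom^\infty(\Delta_a,\Delta_b)=0$ for $a\neq b$. Every object is a finite direct sum of shifts of the $\Delta_a$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:ff}(b), we may compute morphisms over $\tT^\ul$. Write $\langle X\rangle$ for the thick subcategory of $D_\e(\tT^\ul)$ generated by the shifts of $X$ and the negligible objects.

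We first show that, for $\mu$ a weight of $V_\lambda$, every simple $\tT^\lambda_\mu$-module $S$ lies in $\langle L_\mu\rangle$. We induct on the largest number $k$ of black letters that precede the red letter in a word of $S$. If $k=0$, then $S=L_\mu$.

Suppose that $k>0$. Restrict $S$ so as to split off $k$ initial black letters, and choose a simple submodule $M\boxtimes M'$. By maximality of $k$, all words of $M'$ begin with the red letter. Adjunction gives a surjection $M\circ M'\to S$. The word spaces of $M\circ M'$ with at least $k$ initial black letters form $M\boxtimes M'$, which injects into $S$. Hence all composition factors of the kernel lie in $\langle L_\mu\rangle$ by induction. The module $M\circ M'$ is negligible by Proposition \ref{prop:black}, so $S\in\langle L_\mu\rangle$.

Now let $L'_\mu$ be the left-right reflection of $L_\mu$, and set $\Delta'_a=L'_{a_1}\circ\dots\circ L'_{a_m}$. Reflection fixes the $p_d$, so the reflection of what we just proved gives $L_\mu\in\langle L'_\mu\rangle$. Replacing one factor at a time, we obtain
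\begin{equation}\label{eq:mirror}
\Delta_a\in\langle\Delta'_a\rangle.
\end{equation}

Suppose that $\Hom^\infty(\Delta_a,\Delta_b)\neq0$. Lemmas \ref{lem:ff}(a) and \ref{lem:mixed}(b) give $a\succeq b$. By \eqref{eq:mirror}, we also have $\Hom^\infty(\Delta'_a,\Delta'_b)\neq0$. The reflection of Lemma \ref{lem:ff}(a) then gives $a_j+\dots+a_m\geq b_j+\dots+b_m$ for all $j$, that is, $b\succeq a$. Hence $a=b$. In that case $\Ext(\Delta_a,\Delta_a)=\C$, so $\Hom^\infty(\Delta_a,\Delta_a)=\bF$.

Finally, the $\Delta_a$ generate $D_\e(T^\ul)$. Indeed, truncation shows that the simple modules generate, and the composition series of the standard modules are unitriangular. For an object $X$, consider the evaluation map
\[
\bigoplus_a\Hom^\infty(\Delta_a,X)\otimes_\bF\Delta_a\to X.
\]
Its source is a finite sum, by Lemma \ref{lem:mixed}(b). It induces an isomorphism on $\Hom^\infty(\Delta_b,-)$ for all $b$, and so on $\Hom^\infty(Y,-)$ for all $Y$. Thus it is an isomorphism.
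\end{proof}

\section{States and cobordisms}\label{sec:cob}

\subsection{The localized invariant}

For a diagram $D$, set
\[
\Phi(D)_{ba}=\Hom^\infty(\Delta_b,\Phi(D)\Delta_a).
\]
By Theorem \ref{thm:ss}, composition is matrix multiplication:
\begin{equation}\label{eq:matrix}
\Phi(D'D)_{ca}=\bigoplus_b\Phi(D')_{cb}\otimes_\bF\Phi(D)_{ba}.
\end{equation}
This decomposition is natural with respect to maps of the mixed bimodules $\Phi(D)$ and $\Phi(D')$.

A state of $D$ determines a sequence of weights on each horizontal slice. A strand with weight $\mu$ contributes $\mu$ if it points up, and $-\mu$ if it points down.

\begin{prop}\label{prop:states}
Iterating \eqref{eq:matrix} decomposes $\Phi(D)_{ba}$ into rank one $\bF$-modules, one for each state of $D$ with bottom sequence $a$ and top sequence $b$.
\end{prop}

\begin{proof}
It suffices to treat crossings, rightmost cups, and rightmost caps.

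Since $\Ext(\Delta_a,\nabla_b)$ is $\C$ for $a=b$ and zero otherwise, $\nabla_b\cong\Delta_b$ in $D^\infty$. Applying Lemma \ref{lem:mixed}(b) to $\Hom^\infty(X,\nabla_b)$ shows that the multiplicity of $\Delta_b$ in $X$, counted with signs, is the coefficient of $[\Delta_b]$ in $[X]$ at $q=1$. A crossing is an equivalence, so it sends $\Delta_a$ to a shift of a single $\Delta_b$. At $q=1$ the braiding is the flip, so $b=s_ja$.

The module $\cL$ has weight zero, so in $D^\infty$ it is a sum of shifts of the $\Delta_{(\mu,-\mu)}$, say with multiplicities $m_\mu$. Then $\Delta_a\circ\cL$ is the sum of the $\Delta_{(a,\mu,-\mu)}$ with the same multiplicities. By adjunction, the ranks for a cap are the transposes of those for a cup. The zigzag relation on a single strand now says that each $m_\mu$, multiplied by another non-negative integer, equals $1$. Hence $m_\mu=1$.
\end{proof}

For a link, Proposition \ref{prop:states} is part (2) of Theorem \ref{thmLee}, whose proof is now complete.

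A \emph{movie} is a sequence of diagrams related by births, deaths, saddles, and the moves listed in the proof of Proposition \ref{prop:lift}. To births, deaths, and saddles we assign the lifted adjunction maps. To the other moves we assign isomorphisms given by that proposition. By (W2), the composite for a link cobordism has the degree stated in Theorem \ref{thmFunct}.

\begin{prop}\label{prop:nonzero}
Consider a movie of a tangle cobordism $\Sigma$ with no closed components. After localization, the matrix entry of the induced map between two states is non-zero if and only if they are restrictions of a common state of $\Sigma$.
\end{prop}

\begin{proof}
First consider a single step. By naturality of \eqref{eq:matrix}, its map preserves the weights on the slices below and above the part that changes. For an isotopy, this part has no closed components, so these weights determine the state. The claim follows because the map is invertible.

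For a saddle, preservation of these weights forces the cup and the cap to carry the same weight. On the summand $\Delta_{(a,\mu,-\mu)}$ of $C\Delta_a$, the identity $C\to CKC\to C$ says that the product of the $\mu$-entries of a birth and a saddle is $1$. Both are therefore non-zero. The other adjunction treats deaths and the opposite saddle.

In general, a matrix entry is thus a sum of non-zero terms, one for each state of $\Sigma$ with the given restrictions. When $\Sigma$ has no closed components, there is at most one such state.
\end{proof}

\subsection{Centers and spaces of maps}

Following Khovanov \cite{Kh}, we compare the two sides of a movie move by showing that they lie in a one-dimensional space. This requires control of the center of $T^\ul_\mu$. The recursion in the next proof is of the kind used in \cite{CL}.

\begin{lem}\label{lem:center}
If $T^\ul_\mu\neq0$, then its center is non-negatively graded, with degree zero part $\C$.
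\end{lem}

\begin{proof}
We first show that $T^\ul_\mu$ has only one block. Each $\Delta_a$ lies in a single block. A pure braid permutes the blocks and fixes each $[\Delta_a]$ at $q=1$, up to sign, so it preserves each block. To first order at $q=1$, the standard pure braid generator linking strands $j$ and $k$ acts by a non-zero multiple of the Casimir tensor on those two factors, plus a scalar. The span of the $[\Delta_a]$ in a block is thus stable under these Casimir tensors. It follows that the block of $\Delta_a$ is unchanged by the move
\[
(a_j,a_k)\mapsto(a_j+\alpha,\,a_k-\alpha),
\]
for any root $\alpha$ with $\langle\alpha^\vee,a_j\rangle=-1$ and $\langle\alpha^\vee,a_k\rangle=1$.

These moves connect all sequences with sum $\mu$. To see this, note that the claim is invariant under the Weyl group, so we may take $\mu$ dominant. If $a_1\neq\lambda_1$, there is a simple root $\alpha$ with $\langle\alpha^\vee,a_1\rangle=-1$. By dominance, $\langle\alpha^\vee,a_k\rangle=1$ for some $k$, and the move raises $a_1$. We can thus reach $a_1=\lambda_1$, and we finish by induction on $m$.

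It remains to show that a nilpotent homogeneous central element $z$ of degree $\leq0$ vanishes. We use descending induction on $(\mu,\mu)$. The complexes of Chuang and Rouquier \cite{CR} give graded derived equivalences between the algebras for Weyl-conjugate weights. These identify the centers, so we may again take $\mu$ dominant. If $\mu=\sum\lambda_j$, the algebra is $\C$, so assume otherwise.

Fix $i$ and put $q_i=q^{d_i}$. Let $\zeta(\nu)$ be the graded dimension of the center in weight $\nu$. Let $f(\nu)$ be the graded dimension of the endomorphisms of $F_i$ on modules of weight $\nu$. For $n=\langle\alpha_i^\vee,\nu\rangle>0$, biadjunction and the relation $E_iF_i\cong F_iE_i\oplus\id^{\oplus[n]}$ give
\[
f(\nu)=(1+q_i^2+\dots+q_i^{2n-2})\,\zeta(\nu)+q_i^{2n}f(\nu+\alpha_i).
\]
The inductive hypothesis applies to all the weights $\mu+k\alpha_i$ with $k\geq1$. Hence the only endomorphisms of degree $\leq0$ of $F_i$ in weight $\mu+\alpha_i$ are scalars. Since $z$ is nilpotent, it acts by zero on every module $F_iM$ of weight $\mu$. This holds for all $i$, so $z=0$ by (T4).
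\end{proof}

Let $t$ and $t'$ be crossingless tangles with the same boundary. Gluing them along their endpoints gives a collection of circles. If the circle $c$ has label $\lambda_c$ and contains $n_c$ endpoints, set
\[
e(t,t')=\sum_c\Big(\frac{n_c}{2}-1\Big)\delta(\lambda_c).
\]
This is the degree of any cobordism from $t$ to $t'$ that is a union of disks.

\begin{lem}\label{lem:rigid}
In each weight, the space of maps of mixed bimodules $\Phi(t)\to\Phi(t')$ of degree $e(t,t')$ has dimension at most one.
\end{lem}

\begin{proof}
By biadjunction, a cup or cap at the top or bottom of one tangle can be transferred to the other tangle. This changes the degree of a map by exactly the change in $e(t,t')$. By Proposition \ref{prop:lift}, closed components can be moved to the far right.

If either tangle has an arc with both ends on the same side, transferring an innermost such arc lowers the number of endpoints. We may therefore assume that both tangles consist of vertical strands and circles. Further transfers move all circles to $t'$, and then make both $t$ and $t'$ the same sequence of rightmost cups. Now $e(t,t')=0$. By Lemma \ref{lem:mixed}(a), the maps in question are the degree zero endomorphisms of an exact functor between module categories. This functor is fully faithful by Lemma \ref{lem:ff}(c), so its endomorphisms form the center of its source. Lemma \ref{lem:center} completes the proof.
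\end{proof}

\subsection{Functoriality}

We remove the remaining scalars by evaluating on one state of the deformed theory. In type $A$, this idea is due to Blanchet \cite{Bl} and Ehrig, Tubbenhauer, and Wedrich \cite{ETW}.

\begin{proof}[Proof of Theorem \ref{thmFunct}]
By \cite{CRS}, movies of isotopic cobordisms are related by a finite list of movie moves, here taken with all orientations and labels. The list is also displayed in \cite{Kh}. Each move is of one of two kinds.

The first kind exchanges the order of two steps that take place at disjoint heights. The two induced maps agree up to sign, by the interchange law.

In the second kind, the two sides are movies between small tangles $t$ and $t'$, with vertical strands added. The surface is an isotopy, an isotopy together with one birth, death, or saddle, or an isotopy together with a cancelling pair of these. In every case it is a union of disks. The tangles $t$ and $t'$ become isotopic to crossingless tangles after composing both with the same braids at the top and bottom. Since braids act invertibly, Lemma \ref{lem:rigid} places the two induced maps in a space of dimension at most one.

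Thus, for any movie move between link diagrams, the two induced maps are linearly dependent.

Call a state \emph{highest} if it assigns to each $\lambda$-labeled component the weight $\lambda$. For each link diagram, choose a homogeneous generator of the summand of the localized homology that belongs to the highest state. By Proposition \ref{prop:nonzero}, the matrix entry of a single step between these generators is a non-zero scalar times a Laurent monomial in the $U_d$. Rescale the map of each step between link diagrams so that this scalar is $1$.

The surface in a movie move has no closed components. Hence only highest intermediate states contribute to its entry between highest states. On both sides of the move, this entry is therefore a Laurent monomial with coefficient $1$. As the two maps are linearly dependent over $\C$, they are equal in $D_\e(\C)$.

Applying $\mathbf K$ gives the required functor, and setting the $U_d$ to zero gives the functoriality of $H_\g$.
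\end{proof}

\section{Concordance invariants}\label{sec:conc}

Fix a minuscule weight $\lambda$, label all components by it, and write $\delta=\delta(\lambda)$. Cut a knot $J$ open to obtain an upward $(1,1)$-tangle. Since $T^\lambda_\lambda=\C$, its invariant in weight $\lambda$ is a dg $\Lambda$-module $M(J)$, which we take to be finite-dimensional. Set
\[
\overline\cC(J)=\mathbf K(M(J)).
\]
By Proposition \ref{prop:states}, the homology of $\overline\cC(J)\otimes_\bS\bF$ has rank one. For the unknot, $M(J)=\C$. Connected sum is composition of tangles, so
\begin{equation}\label{eq:sum}
M(J\#J')\cong M(J)\otimes M(J').
\end{equation}

\subsection{Braid closures}

We need an analogue of Plamenevskaya's class \cite{Pl}.

Suppose that two adjacent upward strands have $a_j=a_{j+1}=\lambda$. By (W1) and Lemma \ref{lem:mixed}(a), a positive crossing $\sigma_j$ admits an isomorphism $\Delta_a\to\Phi(\sigma_j)\Delta_a$, of some degree $\kappa$ that depends only on $\lambda$. The braiding acts on the square of a highest weight vector by $q^{(\lambda,\lambda)}$, and the twist is $\pm q^{(\lambda,\lambda+2\rho)}$. Since we normalized by the writhe, the internal part of $\kappa$ is $\pm(2\rho,\lambda)$. The sign depends on which crossing is assigned to $B_j$, and changing this convention replaces each link by its mirror image. We fix the convention for which the sign is $+$.

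\begin{prop}\label{prop:braid}
If $J$ is the closure of a braid $\beta$ with $b$ strands and writhe $w$, then $\overline\cC(J)$ has a homology class of degree $(b-1-w)\delta$ that remains non-zero over $\bF$.
\end{prop}

\begin{proof}
We define tangles $N_b$ from one upward point to $b$ upward points followed by $b-1$ downward points. Let $N_1$ be the identity. Obtain $N_{b+1}$ from $N_b$ by adding a rightmost cup whose left end points up, and moving that end to the left past the previous downward strands, using the crossings assigned to the $B_j$. Each new arc lies on the same side of all previous arcs. Hence $N_b$ is isotopic to a family of nested cups followed by a braid on the downward strands. If $\overline N_b$ is the reflected tangle, then $\overline N_b\,\beta\,N_b$ is the knot $J$ cut open.

Let $\Delta^{(b)}$ be the standard module for the sequence with $b$ entries $\lambda$ followed by $b-1$ entries $-\lambda$. We claim that $\Phi(\overline N_b)\Delta^{(b)}$ has one-dimensional cohomology.

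First consider $K\Delta_{(\lambda,-\lambda)}$. By (W1) and the first Reidemeister move, it is a shift of $K\Delta_{(-\lambda,\lambda)}$. By adjunction, its cohomology is dual to $\Ext(\Delta_{(-\lambda,\lambda)},\cL)$. The sequence $(-\lambda,\lambda)$ is minimal for $\succeq$, so $\Delta_{(-\lambda,\lambda)}$ is projective by Lemma \ref{lem:ff}. This $\Ext$ space thus lies in one homological degree, and its dimension is its Euler characteristic. That is $1$, by Lemma \ref{lem:mixed}(b) and Proposition \ref{prop:states}.

By (W1), the first crossings in $\overline N_b$ send $\Delta^{(b)}$ to a shift of $\Delta^{(b-1)}\circ\Delta_{(\lambda,-\lambda)}$. By Lemma \ref{lem:ff}(c) and the previous paragraph, the next cap sends this to a shift of $\Delta^{(b-1)}$. The claim follows by induction.

Put $X=\Phi(N_b)\C$. By the claim and biadjunction, $\Hom^\bullet(X,\Delta^{(b)})$ and $\Hom^\bullet(\Delta^{(b)},X)$ are free of rank one over $\bS$. If the cohomology in the claim lies in degree $e$, their generators $\pi$ and $\iota$ have degrees $(b-1)\delta+e$ and $(b-1)\delta-e$. In $D^\infty$, the map $\pi$ is a split surjection and $\iota$ is a split injection, by Theorem \ref{thm:ss}. Hence
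\[
X\xrightarrow{\ \pi\ }\Delta^{(b)}\cong\Phi(\beta)\Delta^{(b)}\xrightarrow{\ \Phi(\beta)\iota\ }\Phi(\beta)X
\]
is non-zero in $D^\infty$. It has degree $2(b-1)\delta+w\kappa$. By adjunction, it gives a homology class of $\overline\cC(J)$ of degree $(b-1)\delta+w\kappa$ that is non-zero over $\bF$.

Finally, take $b=2$ and $w=1$. Then $J$ is the unknot, so $\delta+\kappa$ is the degree of a monomial in $\bS$. Its internal degree is zero, so this monomial is $1$. Thus $\kappa=-\delta$.
\end{proof}

\subsection{The slice genus bound}

Setting all $U_d$ equal to $1$ turns $\overline\cC(J)$ into the vector space $M(J)$ with differential $\partial+\sum\e_d$. Its homology is one-dimensional, because a graded complex over $\bF$ is homotopy equivalent to its homology. From now on, cycles and boundaries refer to this differential.

Fix an admissible $\ell$. Let $M(J)_{\leq u}$ and $M(J)_{<u}$ be the spans of the homogeneous elements $y$ with $\ell(\deg y)\leq u$ and $\ell(\deg y)<u$, respectively.

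\begin{defn}
We set
\[
s_\ell(J)=-\min\{u\mid M(J)_{\leq u}\text{ contains a cycle that is not a boundary}\}.
\]
\end{defn}

The remaining argument follows the pattern of \cite{Ra,Pl}.

\begin{proof}[Proof of Theorem \ref{thmSlice}]
Since $\ell(\deg U_d)\geq0$, an $\bS$-linear chain map $\overline\cC(J)\to\overline\cC(J')$ of degree $e$ specializes to a map that sends $M(J)_{\leq u}$ into $M(J')_{\leq u+\ell(e)}$. Applied to homotopy equivalences, this shows that $s_\ell$ is a knot invariant. It vanishes on the unknot. As a function of $\ell$, the number $-s_\ell(J)$ is a minimum of maxima of finitely many linear functions, so it is continuous and piecewise linear.

Let $\Sigma$ be a connected oriented cobordism of genus $g$ from $J$ to $J'$. Removing a neighborhood of an arc in $\Sigma$ from $J$ to $J'$ gives a cobordism between the cut open knots. In a movie for it, the saddles outnumber the births and deaths by $2g$, so the induced map has degree $2g\delta$. By Proposition \ref{prop:nonzero}, it is an isomorphism on localized homology. Hence $s_\ell(J')\geq s_\ell(J)-2g$. Reversing $\Sigma$, we get
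\[
|s_\ell(J)-s_\ell(J')|\leq2g.
\]
Thus $s_\ell$ is a concordance invariant, and $|s_\ell(J)|\leq2g_4(J)$.

For additivity, let $u=-s_\ell(J)$ and $u'=-s_\ell(J')$, and choose cycles $y$ and $y'$ realizing these minima. By \eqref{eq:sum}, the cycle $y\otimes y'$ generates the homology for $J\#J'$, so $-s_\ell(J\#J')\leq u+u'$.

Conversely, $y$ is not the sum of a boundary and an element of $M(J)_{<u}$. There is therefore a linear functional $\varphi$ that kills both subspaces and has $\varphi(y)=1$. Choose $\varphi'$ similarly. Then $\varphi\otimes\varphi'$ kills all boundaries and $M(J\#J')_{<u+u'}$, and is non-zero on $y\otimes y'$. Hence every cycle in $M(J\#J')_{<u+u'}$ is a boundary, and $s_\ell(J\#J')=s_\ell(J)+s_\ell(J')$.

Lastly, the class of Proposition \ref{prop:braid} specializes to a cycle in $M(J)_{\leq b-1-w}$ that is not a boundary. Thus $s_\ell(J)\geq w-b+1$. For a positive braid, Seifert's algorithm gives a surface of genus $(w-b+1)/2$, so $w-b+1=s_\ell(J)=2g_4(J)$.
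\end{proof}

\end{document}
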